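# The Chamanara surface is ergodic in almost every direction, and a sharp threshold for order-reversing interval exchanges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the straight-line flow on every Chamanara (baker's) surface is ergodic in almost every direction. We also prove that the von Neumann–Kakutani map composed with almost every rotation is ergodic. More generally, cut the boundary of a centrally symmetric convex polygon into countably many segments and glue opposite segments. Let $r_n$ be the total length of all but the $n$ longest glued segments. If $\sum n^{-2}\log(1/r_n)=\infty$, then almost every direction is ergodic. This condition on the lengths is optimal, because almost every direction is non-ergodic whenever the set of cut points has positive logarithmic capacity.

## 1. Introduction

### The problem and earlier work

Kerckhoff, Masur and Smillie [KMS] proved that the flow on a compact translation surface is uniquely ergodic in almost every direction. The basic examples of finite area and infinite genus are Chamanara's surfaces $B_a$, $0<a<1$, also called baker's surfaces [C]. For these, even ergodicity of the area in almost every direction has been open. Delecroix, Hubert and Valdez [DHV, Chapter 1] ask in which directions $B_a$ has a dense trajectory, and note that very little is known about a generic direction.

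The best earlier results known to me are the following.

* Treviño [T] proved ergodicity on finite-area surfaces in directions whose Teichmüller orbit recurs modulo the Veech group, and gave a geometric criterion for individual directions. The Veech group of $B_{1/2}$ is finitely generated and of the second kind [C, HR], so its recurrent directions have measure zero.
* Hooper [H] proved unique ergodicity in "renormalizable" directions on certain finite-area surfaces with two affine multitwists. These directions also lie in the limit set of the Veech group.
* Bruin and Lukina [BL] studied the von Neumann–Kakutani map $\mathfrak a$ composed with a permutation of equal intervals, which includes every *rational* rotation. They proved that Lebesgue measure is ergodic exactly when there are no periodic points.
* Fougeron and Schmidhuber [FS] proved in 2026 that proper irreducible tail-reversing interval exchanges, a class modelled on baker's surfaces, are uniquely ergodic for a dense $G_\delta$ set of lengths. They leave measure-theoretic genericity open. They also explain the difficulty met by earlier truncation methods of Málaga Sabogal–Troubetzkoy and Rafi–Randecker.

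### Results

Let $Q\subset\mathbb C$ be a compact convex polygon of area 1 with $Q=-Q$. Let $K=-K\subset\partial Q$ be a compact set of length zero that contains the vertices. The components of $\partial Q\setminus K$ are called *sides*. Delete $K$ and glue each side $e$ to $-e$ by a translation. This gives a translation surface $X=X(Q,K)$.

In each direction $\theta$, the flow $\varphi^\theta_t$ preserves area and is defined for all time almost everywhere. Indeed, $K$ has length zero, and Poincaré recurrence for the return map to the sides rules out infinitely many crossings in finite time.

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the lengths of the sides, counted once for each pair $\pm e$. Put $r_n=\sum_{j>n}\lambda_j$.

**Theorem A.** *Suppose that*
$$\sum_{n\ge1}\frac{\log(1/r_n)}{n^2}=\infty. \tag{$*$}$$
*Then for almost every $\theta$ the flow $\varphi^\theta$ on $X$ is ergodic with respect to area.*

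The surface $B_a$ is the case of a square whose edges are each cut into consecutive segments of lengths $(1-a)a^{j}$, $j\ge0$. Here $r_n$ decays exponentially, so $(*)$ holds.

**Corollary.** *For every $a\in(0,1)$, the flow on $B_a$ is ergodic in almost every direction. In these directions almost every trajectory is dense and equidistributed.*

**Theorem B.** *If $K$ has positive logarithmic capacity, then for almost every $\theta$ the flow $\varphi^\theta$ has a bounded invariant function all of whose level sets have area zero. In particular it is not ergodic.*

The two theorems combine to give an exact threshold. Let $\lambda_1\ge\lambda_2\ge\cdots>0$ have sum 1 and tails $r_n$. An *arrangement* is a family of disjoint open subintervals of $(0,1)$ with these lengths. Its *reversal* $S$ translates each interval $(a,b)$ onto $(1-b,1-a)$. Let $R_\alpha(x)=x+\alpha \bmod 1$.

**Theorem C.** *If $(*)$ holds, then for every arrangement $S\circ R_\alpha$ is ergodic for almost every $\alpha$. If $(*)$ fails, there is an arrangement for which $S\circ R_\alpha$ is non-ergodic for almost every $\alpha$.*

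The map $\mathfrak a$ is the reversal of the intervals $(1-2^{1-n},1-2^{-n})$. Hence $\mathfrak a\circ R_\alpha$ is ergodic for almost every $\alpha$. Lengths proportional to $\exp(-n^{0.99})$ already allow the opposite behaviour.

All these statements concern Lebesgue measure. I make no claim about unique ergodicity.

### Method

One step uses a truncation like that in [BL]. Outside a tail of length $2^{-k}$, a rotated odometer is an exchange of only $O(k)$ intervals, so the orbits that avoid the tail belong to a finite system. Bruin and Lukina use this to describe periodic intervals, to renormalize, and to bound entropy. We use it to identify the cylinders of $X$ of width greater than $2^{-k}$ with those of a surface of finite genus (§2).

Two new estimates then compete. A Bessel inequality shows that a function of mean zero cannot have large averages on too many cylinders (§3). On the other hand, the finite surfaces have many cylinders, with an error only polylogarithmic in the genus (§4). Condition $(*)$ is what makes the comparison succeed (§5).

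The use of the Dirichlet form is inspired by Forni [F], by [T], and by the recent work on irrational triangular billiards [O]. Detecting cylinders through a Laplacian on the Teichmüller disc is inspired by Eskin, Kontsevich and Zorich [EKZ]. No result of those papers is used.

### Notation and quoted facts

We write $|E|$ for the measure of $E$ and $\mathbb D$ for the unit disc. Directions lie in $\mathbb T=\mathbb R/\pi\mathbb Z$, identified with $[0,\pi)$. The letter $A$ denotes absolute constants that may change from line to line.

We use the following standard facts about quasiconformal maps [A, Chapter V; AIM, Chapter 5]. Let $\nu$ be measurable on $\mathbb C$ with $|\nu|\le1$.

**(Q1)** For $\zeta\in\mathbb D$ there is a unique quasiconformal homeomorphism $\phi_\zeta$ of $\mathbb C$ that fixes $0$ and $1$ and satisfies $\bar\partial\phi_\zeta=\zeta\nu\,\partial\phi_\zeta$. The value $\phi_\zeta(z)$ is jointly continuous in $(\zeta,z)$ and holomorphic in $\zeta$.

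**(Q2)** For distinct nonzero $a,b$,
$$\frac{d}{d\zeta}\Big|_{\zeta=0}\log\frac{\phi_\zeta(a)}{\phi_\zeta(b)}
=-\frac1\pi\int_{\mathbb C}\nu(z)\Big(\frac1{z(z-a)}-\frac1{z(z-b)}\Big)\,d^2z .$$
This is the usual first variation formula, rescaled.

**(Q3)** If $\nu=0$ outside $\mathbb D$, one may instead normalize by $\phi_\zeta(z)=z+O(1/z)$ at infinity. The dependence on $\zeta$ is still holomorphic, and $|\phi_\zeta|\le2$ on $\mathbb D$.

## 2. Cylinders and finite models

A *cylinder* $C$ is a connected component of the union of all closed geodesics in some direction $\theta_C\in\mathbb T$. It is isometric to $(\mathbb R/\ell_C\mathbb Z)\times(0,w_C)$. We call $w_C$ its *width* and $\mu_C=w_C/\ell_C$ its *modulus*. Let $\mathcal C$ be the set of cylinders that contain the midpoint of some side.

A geodesic through a point of $C$ can be prolonged inside $C$ to length at least $w_C$. A side is a geodesic that cannot be prolonged. Hence:
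$$\text{if } C \text{ meets a side } e,\text{ then } w_C\le \operatorname{length}(e). \tag{1}$$

For $k\ge1$ let $n_k$ be the least $n\ge1$ with $r_n\le2^{-k}$. Since $1/n_k$ is comparable to $\sum_{n\ge n_k}n^{-2}$, exchanging the order of summation shows that
$$(*)\iff\sum_{k\ge1}\frac1{n_k}=\infty. \tag{2}$$

Let $K_k$ consist of the vertices of $Q$ and the endpoints of the $n_k$ longest pairs of sides. The *finite model* $X_k=X(Q,K_k)$ has at most $2n_k+O_Q(1)$ pairs of sides.

**Lemma 1.** *The surfaces $X$ and $X_k$ have the same cylinders of width greater than $2^{-k}$. There are finitely many of them, and they meet no sides other than the $n_k$ retained pairs.*

*Proof.* Both surfaces contain the open set formed by the interior of $Q$ and the retained sides. Every other side of either surface has length at most $r_{n_k}\le2^{-k}$. By (1), a cylinder of width greater than $2^{-k}$ in either surface lies in the common open set. It is therefore contained in a cylinder of the other surface of at least the same width. Applying this in both directions proves equality.

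These cylinders have circumference less than $2^k$. A compact translation surface with finitely many marked points has only finitely many cylinders of bounded circumference. ∎

Define
$$J_C=\{\theta\in\mathbb T:\operatorname{dist}(\theta,\theta_C)<\mu_C/8\},$$
$$\mathcal C_k=\{C\in\mathcal C:2^{-k}<w_C\le2^{1-k}\},\qquad
\mathcal C_k(\theta)=\{C\in\mathcal C_k:\theta\in J_C\}.$$

**Lemma 2.** *The cylinders in $\mathcal C_k(\theta)$ are pairwise disjoint, and there are at most $n_k$ of them.*

*Proof.* Suppose distinct $C,C'\in\mathcal C_k(\theta)$ meet. Their directions then differ by an angle $\gamma$ with $0<\gamma<(\mu_C+\mu_{C'})/8$.

A closed geodesic of $C'$ crosses $C$ completely, so $\ell_{C'}\sin\gamma\ge w_C>w_{C'}/2$. Thus $\gamma>\mu_{C'}/2$, and likewise $\gamma>\mu_C/2$. This is a contradiction.

By Lemma 1, each cylinder in $\mathcal C_k$ contains one of $n_k$ given midpoints. Disjointness now gives the count. ∎

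## 3. A Bessel inequality for cylinders

Fix $\psi\in C_c^\infty(0,1)$ with $\psi\ge0$ and $\int\psi=1$. On a cylinder $C$ with transverse coordinate $y\in(0,w_C)$, put $u_C=\psi(y/w_C)$. Extend $u_C$ by zero, so that $u_C\in C_c^\infty(X)$. For a function $f$ put
$$f_C=\frac1{|C|}\int_X f\,u_C .$$
This is a weighted mean of the averages of $f$ over the closed geodesics of $C$.

**Proposition 3.** *If $f\in L^2(X)$ is real and $\int f=0$, then*
$$\sum_C\mu_C\,|C|^2f_C^2<\infty,$$
*where the sum is over all cylinders in all directions.*

*Proof.* We first show that the gradients $\nabla u_C$ are pairwise orthogonal in $L^2$. Distinct parallel cylinders are disjoint, so suppose $\theta_C\ne\theta_{C'}$. Write $\nabla u_C=g_C\,\mathbf n_C$, where $\mathbf n_C$ is a constant unit vector normal to $\theta_C$. By Stokes' theorem,
$$0=\int_Xdu_C\wedge du_{C'}=\det(\mathbf n_C,\mathbf n_{C'})\int_Xg_Cg_{C'} .$$
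The determinant is nonzero. Hence $\int g_Cg_{C'}=0$, and so $\int\nabla u_C\cdot\nabla u_{C'}=0$.

Also $\|\nabla u_C\|_2^2=\|\psi'\|_2^2/\mu_C$. For a finite set of cylinders, let $\Sigma$ be the corresponding partial sum and put $u=\sum\mu_C|C|f_C\,u_C$. Then
$$\int fu=\Sigma,\qquad \|\nabla u\|_2^2=\|\psi'\|_2^2\,\Sigma .$$
Since $\int f=0$, the Poincaré inequality on the interior of $Q$ gives $|\int fu|\le c_Q\|f\|_2\|\nabla u\|_2$. Therefore $\Sigma\le c_Q^2\|\psi'\|_2^2\|f\|_2^2$. ∎

## 4. Many cylinders, almost uniformly in the genus

In this section $K$ is finite and $X=X(Q,K)$ has $N-1$ pairs of sides. Thus $N\ge3$. Put $L=\log N$.

**Proposition 4.** *Let $0<\rho\le1$, and let $B\subset Q$ be a measurable set at distance at least $\rho$ from $\partial Q\cup\{0\}$. For every $T\ge1$,*
$$\sum_{\substack{C\in\mathcal C\\ w_C\ge\rho e^{-T}/4}}\mu_C\,|C\cap B|\ \ge\ \frac{|B|\,T}{2\pi}-A\Big(\sqrt T\,L^{5/2}+\log\frac1\rho\Big).$$

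### 4.1 The hyperelliptic quotient and its deformations

Let $\xi$ denote the flat coordinate. The map $\iota(\xi)=-\xi$ is an involution of $X$. Its fixed points $p_1,\dots,p_N$ are the centre of $Q$ and the midpoints of the sides.

Compactify $X$ by restoring $K$. The quotient by $\iota$ is the disc $Q/\pm$ with each of its $N-1$ boundary arcs folded at its midpoint. This is a sphere, and all of $K$ becomes a single point, which we place at infinity. We obtain a holomorphic double cover $z_0:X\to\mathbb C$, branched exactly at the $p_j$.

For $\zeta\in\mathbb D$, give $X$ the flat charts $\xi_\zeta=\xi+\zeta\bar\xi$. In these charts $X$ has area $1-|\zeta|^2$. Its cylinders are the same sets as before, and the modulus of $C$ becomes
$$\mu_C\,\Pi_\zeta(\theta_C),\qquad\text{where }\ \Pi_\zeta(\theta)=\frac{1-|\zeta|^2}{|e^{2i\theta}+\zeta|^2}. \tag{3}$$

The function $z_0'/\overline{z_0'}$ is $\iota$-invariant, so it defines a function $\nu$ almost everywhere on $\mathbb C$. Take $\phi_\zeta$ from (Q1) and put $z_\zeta=\phi_\zeta\circ z_0$. Then $\bar\partial z_\zeta=\zeta\,\partial z_\zeta$, so $z_\zeta$ is holomorphic in the charts $\xi_\zeta$.

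The function $(dz_\zeta/d\xi_\zeta)^2$ is $\iota$-invariant, holomorphic on $X$ and meromorphic on the compactification. It is therefore a polynomial in $z_\zeta$. Its roots are the points $z_\zeta(p_j)$, and they are simple.

Fix $x\in X\setminus\{p_1,\dots,p_N\}$. Put
$$\kappa(\zeta)=\frac{dz_\zeta}{d\xi_\zeta}(x),\qquad
z=\frac{z_\zeta-z_\zeta(x)}{\kappa(\zeta)},\qquad
b_j(\zeta)=\frac{z_\zeta(p_j)-z_\zeta(x)}{\kappa(\zeta)} .$$
By Cauchy's estimates, $\kappa$ is the locally uniform limit of $(z_\zeta(x+h)-z_\zeta(x))/((1+\zeta)h)$ as real $h\to0$. So $\kappa$ and the $b_j$ are holomorphic and nowhere zero on $\mathbb D$. In the coordinate $z$,
$$d\xi_\zeta^2=\frac{dz^2}{P(z)},\qquad P(z)=\prod_{j=1}^N\Big(1-\frac z{b_j}\Big),\qquad
\int_{\mathbb C}\frac{d^2z}{|P(z)|}=\frac{1-|\zeta|^2}2. \tag{4}$$

Let $d_1\le d_2\le\dots\le d_N$ be the numbers $|b_j|$ in increasing order. They depend on $(x,\zeta)$. We will show that $d_2$ must become small as $|\zeta|\to1$, while on average $d_3$ cannot keep pace. A large ratio $d_3/d_2$ will produce a cylinder through $x$.

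### 4.2 The two nearest branch points

**Lemma 5.** *For every $\zeta\in\mathbb D$:*

1. *$d_1d_2\le1-|\zeta|^2$ for every $x$;*
2. *$\int_X\log(d_2/d_1)\,dx\le3$, where $dx$ is the original area.*

*Proof.* (1) Label the roots so that $|b_1|=d_1$. On the disc $|z|<d_2$, the function $(1-z/b_1)/P(z)$ is holomorphic and has value 1 at the origin. On this disc we also have $|1-z/b_1|\le2d_2/d_1$. The mean value inequality gives
$$\int_{|z|<d_2}\frac{d^2z}{|P|}\ge\frac{d_1}{2d_2}\,\pi d_2^2 .$$
Now use (4).

(2) Work in the coordinate $z_\zeta$, and write $c_j=z_\zeta(p_j)$. Area pushes forward to a probability measure $\sigma$ on $\mathbb C$ with density proportional to $\prod_j|z-c_j|^{-1}$. Let $R_j=\frac12\min_{i\ne j}|c_i-c_j|$. The discs $D(c_j,R_j)$ are disjoint.

On the $j$-th disc, $\prod_{i\ne j}|z-c_i|^{-1}$ is subharmonic, so its circular means increase with the radius. Polar coordinates then give
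$$\sigma\big(D(c_j,tR_j)\big)\le t\,\sigma\big(D(c_j,R_j)\big)\qquad(0<t\le1).$$

Suppose $d_1/d_2<t\le1/4$, and let $c_j$ be the root nearest to $z_\zeta(x)$. The triangle inequality gives $|z_\zeta(x)-c_j|<4tR_j$. Hence $|\{x:d_1/d_2<t\}|\le4t$. Integrating this tail bound gives $\int\log(d_2/d_1)\le1+\log4<3$. ∎

**Lemma 6.** *Suppose $M:=\log(d_3/d_2)-L-12>0$ at $(x,\zeta)$. Then $x$ lies in a cylinder $C\in\mathcal C$ with $\mu_C\Pi_\zeta(\theta_C)\ge1+M/\pi$.*

*Proof.* Label the roots so that $|b_j|=d_j$. Put
$$R=\frac{d_3}{100N},\qquad \delta=\frac{|b_1-b_2|}2\le d_2,\qquad U=\log\frac R{2\delta}.$$
Then $d_2<R/2$ and $U\ge M+6$. On $|z|\le R$, the function $g(z)=\prod_{j\ge3}(1-z/b_j)^{-1/2}$, with $g(0)=1$, satisfies $|g-1|\le1/50$.

Consider
$$z(u)=\frac{b_1+b_2}2+\frac{b_1-b_2}2\cosh u,\qquad u\in\mathbb C/2\pi i\mathbb Z,\quad|\operatorname{Re}u|<U .$$
This is the double cover of a filled ellipse inside $|z|<R$, branched at $b_1$ and $b_2$. It therefore identifies this annulus with the preimage of the ellipse in $X$. By (4),
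$$d\xi_\zeta^2=b_1b_2\,g(z(u))^2\,du^2 .$$

Expand $g(z(u))=\sum_nG_ne^{nu}$. Then $|G_0-1|\le1/50$, and $|G_n|\le e^{-|n|U}/50$ for $n\ne0$. So $d\xi_\zeta$ is a constant multiple of $dW$, where
$$W=u+\eta(u),\qquad\eta(u)=\sum_{n\ne0}\frac{G_n}{nG_0}e^{nu}.$$

On the strip $|\operatorname{Re}u|\le U-1$ we have $|\eta|,|\eta'|\le1/10$. Thus $W$ is injective on this strip and commutes with translation by $2\pi i$. By the contraction principle, its image contains $|\operatorname{Re}W|<U-2$.

The region $|\operatorname{Re}W|<U-2$ is therefore an annulus in $X$ swept out by parallel closed geodesics. Its modulus in the charts $\xi_\zeta$ is $(U-2)/\pi\ge1+M/\pi$, and it contains every point with $|\operatorname{Re}u|\le U-3$.

In particular it contains two fixed points of $\iota$, at $u=0$ and $u=\pi i$. At least one of them is the midpoint of a side.

At $x$ we have $z=0$, so $e^{|\operatorname{Re}u|}\le2|\cosh u|+1\le3d_2/\delta$. Hence $U-|\operatorname{Re}u|\ge\log(R/(6d_2))>3$, and the annulus contains $x$. Take $C$ to be the cylinder containing the annulus, and use (3). ∎

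### 4.3 The third branch point

Primes now denote derivatives with respect to $\zeta$.

**Lemma 7.** *Put $D_{ij}=(1-|\zeta|^2)\,|b_i'/b_i-b_j'/b_j|$. Then:*

1. *$D_{ij}\le A\big(1+\big|\log|b_i/b_j|\big|\big)$ for all $i,j$;*
2. *$D_{ij}\le AL^2$ if $|b_i|\ge d_3$ and $|b_j|\ge d_3$.*

*Proof.* Fix $\zeta$. For another parameter $\tilde\zeta$, the chart $\xi_{\tilde\zeta}$ is a constant multiple of $\xi_\zeta+t\,\overline{\xi_\zeta}$, where $t=(\tilde\zeta-\zeta)/(1-\bar\zeta\tilde\zeta)$. So the passage from the coordinate $z$ at $\zeta$ to the coordinate $z$ at $\tilde\zeta$ is a quasiconformal map of $\mathbb C$. It fixes $0$, sends $b_j(\zeta)$ to $b_j(\tilde\zeta)$, and has Beltrami coefficient $tP/|P|$. By (Q2),
$$D_{ij}=\frac1\pi\left|\int_{\mathbb C}\frac P{|P|}\Big(\frac1{z(z-b_i)}-\frac1{z(z-b_j)}\Big)d^2z\right| .$$

The function $\frac1{z(z-b)}-z^{-2}\mathbf 1_{|z|>|b|}$ is integrable, and by scaling its $L^1$ norm does not depend on $b$. Thus, for $|b_i|\le|b_j|$,
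$$D_{ij}\le A+2\int_{|b_i|}^{|b_j|}|I(s)|\frac{ds}s,\qquad
I(s)=\frac1{2\pi}\int_0^{2\pi}\frac{P(se^{i\vartheta})}{|P(se^{i\vartheta})|}e^{-2i\vartheta}\,d\vartheta .$$
Since $|I|\le1$, part 1 follows. For part 2 it suffices to prove
$$\int_{d_3}^\infty|I(s)|\frac{ds}s\le AL^2. \tag{5}$$

Let $s>d_3$ be different from all the $d_j$. Put $q(s)=\#\{j:d_j<s\}\ge3$ and $\tau_j(s)=\min(s/d_j,d_j/s)$. Label the roots so that $|b_j|=d_j$. With $z=se^{i\vartheta}$, the phase $\Psi(\vartheta)=\arg P(z)-2\vartheta$ satisfies
$$\frac{d\Psi}{d\vartheta}=\sum_j\operatorname{Re}\frac z{z-b_j}-2=q(s)-2+\sum_j\pm\operatorname{Re}\frac{y_j}{1-y_j}.$$
Here $y_j$ is whichever of $b_j/z$ and $z/b_j$ has modulus $\tau_j<1$.

We have $\operatorname{Re}\frac y{1-y}=\frac12\big(\frac{1-|y|^2}{|1-y|^2}-1\big)$, and the Poisson kernel has mean 1. So the mean absolute value of the $j$-th term is at most $\min(1,\tau_j/(1-\tau_j))\le2\tau_j$. Since $\int_0^{2\pi}e^{i\Psi}\,d\Psi=0$, it follows that
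$$|I(s)|\le\min\Big(1,\ \frac2{q(s)-2}\sum_j\tau_j(s)\Big).$$

Split $(d_3,\infty)$ into the at most $\log_2N$ ranges on which $2^l\le q(s)<2^{l+1}$. On such a range $q(s)-2\ge2^l/3$.

Each $\tau_j$ has integral 2 against $ds/s$. So the indices $j<2^{l+1}$ contribute at most 24 to the integral over this range.

If there are indices $j\ge2^{l+1}$, put $d=d_{2^{l+1}}$. On the range we have $s\le d$, and these indices contribute at most
$$\int_0^d\min(1,2Ns/d)\frac{ds}s=1+\log(2N).$$
Summing over $l$ proves (5). ∎

**Lemma 8.** *Let $T\ge1$ and $1-r^2=e^{-T}$. For $x\in B$,*
$$\frac1{2\pi}\int_0^{2\pi}\log d_3(x,re^{it})\,dt\ \ge\ \log\rho-A\sqrt T\,L^{5/2}.$$

*Proof.* For each three-element set $\Gamma\subset\{1,\dots,N\}$ put
$$v_\Gamma(\zeta)=\tfrac12\log\sum_{j\in\Gamma}|b_j(\zeta)|^2 .$$
This function is smooth and subharmonic. The derivative $2\partial_\zeta v_\Gamma$ is the mean of the numbers $b_j'/b_j$, $j\in\Gamma$, with weights proportional to $|b_j|^2$.

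At a given $\zeta$, let $i\in\Gamma$ maximize $|b_i|$. The weight of $j$ is at most $|b_j/b_i|^2$. Lemma 7(1) therefore shows that $2\partial_\zeta v_\Gamma$ is within $A/(1-|\zeta|^2)$ of $b_i'/b_i$. Moreover $|b_i|\ge d_3$. By Lemma 7(2), any two triples satisfy
$$|\nabla v_\Gamma-\nabla v_{\Gamma'}|\le\frac{AL^2}{1-|\zeta|^2}. \tag{6}$$

For $\beta>0$ define the smoothed minimum
$$V=-\frac1\beta\log\sum_\Gamma e^{-\beta v_\Gamma}.$$
There are at most $N^3$ triples, so
$$\log d_3-\frac{3L}\beta\le V\le\log d_3+1. \tag{7}$$

Let $\omega_\Gamma$ be the probability weights proportional to $e^{-\beta v_\Gamma}$. Then $\nabla V=\sum\omega_\Gamma\nabla v_\Gamma$, and by (6),
$$\Delta V=\sum_\Gamma\omega_\Gamma\Delta v_\Gamma-\beta\sum_\Gamma\omega_\Gamma|\nabla v_\Gamma-\nabla V|^2\ \ge\ -\frac{A\beta L^4}{(1-|\zeta|^2)^2}.$$
Hence $V+A\beta L^4\log\frac1{1-|\zeta|^2}$ is subharmonic. By (7), the mean of $\log d_3$ on $|\zeta|=r$ is at least
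$$\log d_3(x,0)-1-\frac{3L}\beta-A\beta L^4T .$$

At $\zeta=0$, the coordinate $z$ is injective on the flat disc of radius $\rho$ about $x$. It has derivative 1 at $x$ and omits every $b_j$ on that disc. Koebe's one-quarter theorem gives $d_3(x,0)\ge\rho/4$. Taking $\beta=L^{-3/2}T^{-1/2}$ finishes the proof. ∎

### 4.4 Proof of Proposition 4

Let $1-r^2=e^{-T}$, $|\zeta|=r$ and $x\in B$. Then $\Pi_\zeta\le4e^T$. A cylinder supplied by Lemma 6 thus has $\mu_C\ge e^{-T}/4$. It contains $x$, so $\ell_C\ge\rho$ and $w_C\ge\rho e^{-T}/4$.

Whether or not $M$ is positive, we obtain
$$\pi\sum_{\substack{C\in\mathcal C\\ w_C\ge\rho e^{-T}/4}}\mu_C\,\Pi_\zeta(\theta_C)\,\mathbf 1_C(x)\ \ge\ \log\frac{d_3}{d_2}-L-12 .$$
By Lemma 5(1),
$$\log\frac{d_3}{d_2}=\log d_3-\tfrac12\log(d_1d_2)-\tfrac12\log\frac{d_2}{d_1}\ \ge\ \frac T2+\log d_3-\tfrac12\log\frac{d_2}{d_1}.$$

Average over $|\zeta|=r$ and integrate over $x\in B$. The mean of $\Pi_\zeta(\theta_C)$ over this circle is 1. Lemma 8 and Lemma 5(2) bound the last two terms, and the proposition follows. ∎

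## 5. Proof of Theorem A

We return to a general $X$ satisfying $(*)$. Call an integer $m$ *good* if $n_m\le m^2$. By (2) and Cauchy condensation, $\sum_i2^i/n_{2^i}=\infty$. The powers of two that are not good contribute a finite amount. Hence
$$\sum_{m=2^i\text{ good}}\frac m{n_m}=\infty. \tag{8}$$

On $X\times\mathbb T$ define
$$h_k(x,\theta)=\sum_{C\in\mathcal C_k(\theta)}\mathbf 1_C(x).$$
By Lemma 2, $h_k$ takes only the values 0 and 1.

**Lemma 9.** *There is an absolute constant $c_0>0$ such that, for every measurable $E\subset X\times\mathbb T$,*
$$\liminf_{m\to\infty,\ m\text{ good}}\ \frac1m\sum_{k=1}^m\int_Eh_k\ \ge\ c_0|E| .$$

*Proof.* Fix $\zeta\in\mathbb D$ and a measurable set $B\subset Q$ at positive distance from $\partial Q\cup\{0\}$. The linear map $\xi\mapsto(\xi+\zeta\bar\xi)/\sqrt{1-|\zeta|^2}$ preserves area and changes moduli as in (3). It changes distances and widths by factors bounded in terms of $\zeta$.

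Apply Proposition 4 to the images of $X_m$ and $B$ under this map, with $T=m\log2-T_0$. Choose the constant $T_0=T_0(\zeta,B)$ so large that every cylinder counted has original width greater than $2^{-m}$. By Lemma 1, these cylinders belong to the family $\mathcal C$ of $X$.

For good $m$ the error term is $O(\sqrt m\log^{5/2}m)$. Discarding the finitely many cylinders of width greater than 1, we get
$$\sum_{k=1}^m\sum_{C\in\mathcal C_k}\mu_C\,\Pi_\zeta(\theta_C)\,|C\cap B|\ \ge\ \frac{\log2}{2\pi}|B|\,m-o(m).$$

Cylinders that meet $B$ have circumference bounded below. So those in $\mathcal C_k$ have $\mu_C=O(2^{-k})$. For large $k$ they therefore satisfy $\int_{J_C}\Pi_\zeta\ge\frac15\mu_C\Pi_\zeta(\theta_C)$. Put $H_m=\frac1m\sum_{k\le m}h_k$ and $c_0=\log2/(10\pi^2)$. Then, along good $m$,
$$\liminf\ \frac1\pi\int_{\mathbb T}\int_BH_m(x,\theta)\,\Pi_\zeta(\theta)\,dx\,d\theta\ \ge\ c_0|B| .$$

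Let $H$ be any weak-$*$ limit in $L^\infty$ of the functions $H_m$ along a sequence of good $m\to\infty$. The last inequality says that the Poisson integral of $\theta\mapsto\int_BH(x,\theta)\,dx$ is at least $c_0|B|$ throughout $\mathbb D$. By Fatou's theorem, the function itself is at least $c_0|B|$ almost everywhere.

Since $B$ was arbitrary, $H\ge c_0$ almost everywhere. As $0\le H_m\le1$, weak-$*$ compactness now gives the lemma. ∎

Let $f$ be a real smooth function with compact support in the interior of $Q$ and with $\int f=0$. For almost every $(x,\theta)$, the orbit of $x$ is defined for all time, and the forward and backward time averages of $f$ have a common limit $f^*(x,\theta)$.

**Lemma 10.** *Let $(x,\theta)$ be such a point. If $x\in C_i\in\mathcal C_{k_i}(\theta)$ and $k_i\to\infty$, then $f_{C_i}\to f^*(x,\theta)$.*

*Proof.* Write $C=C_i$. Flow from $x$ in direction $\theta$ for time $\ell_C$, forwards or backwards, choosing the sense that does not approach the nearer boundary of $C$. Since $\theta\in J_C$, this orbit segment stays in $C$. It follows the closed geodesic through $x$ at distance at most $w_C/8$. So the average of $f$ on the segment differs from $f_C$ by at most $2w_C\|\nabla f\|_\infty$, which tends to zero.

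The circumferences $\ell_{C_i}$ are bounded below by the injectivity radius at $x$. Every subsequence therefore has a further subsequence along which the sense is constant and $\ell_{C_i}\to\ell\in(0,\infty]$.

If $\ell=\infty$, the averages tend to $f^*(x,\theta)$ by definition. If $\ell<\infty$, then $\varphi^\theta_{\pm\ell}(x)=x$. The averages then tend to the average over this periodic orbit, which is again $f^*(x,\theta)$. ∎

**Conclusion of the proof.** We claim that $f^*=0$ almost everywhere. Suppose not. By Lemma 10 there are $\delta>0$, an integer $k_0$, and a set $E\subset X\times\mathbb T$ of positive measure such that
$$(x,\theta)\in E,\quad k\ge k_0,\quad x\in C\in\mathcal C_k(\theta)\quad\Longrightarrow\quad|f_C|\ge\delta .$$
Put $a_k=\int_Eh_k\le\pi$. For $k\ge k_0$,
$$a_k\le\frac1\delta\int_{\mathbb T}\sum_{C\in\mathcal C_k(\theta)}|C|\,|f_C|\,d\theta .$$
The inner sum has at most $n_k$ terms by Lemma 2, and $|J_C|\le\mu_C/4$. By the Cauchy–Schwarz inequality,
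$$a_k^2\le\frac{\pi n_k}{4\delta^2}\sum_{C\in\mathcal C_k}\mu_C|C|^2f_C^2 .$$
Proposition 3 therefore gives
$$\sum_k\frac{a_k^2}{n_k}<\infty. \tag{9}$$

On the other hand, by Lemma 9 and the bound $a_k\le\pi$, there are $c,\varepsilon>0$ such that $\sum_{\varepsilon m<k\le m}a_k\ge cm$ for all large good $m$. Since $n_k$ is nondecreasing, Cauchy–Schwarz gives
$$\sum_{\varepsilon m<k\le m}\frac{a_k^2}{n_k}\ \ge\ c^2\,\frac m{n_m}.$$
Sum this over the large good powers of two. Each $k$ occurs in a bounded number of the ranges $(\varepsilon m,m]$. So (8) contradicts (9), and the claim is proved.

Apply the claim to countably many functions $f$ that are dense in the real mean-zero subspace of $L^2(X)$. For almost every $\theta$, the projection onto the $\varphi^\theta$-invariant functions annihilates all of them. Hence $\varphi^\theta$ is ergodic. ∎

## 6. Proof of Theorem B

The involution $\iota(\xi)=-\xi$ is defined for every $K$. The quotient $Z=X/\iota$ is a noncompact Riemann surface.

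**Step 1: $Z$ is simply connected.** The quotient $Z_0$ of the interior of $Q$ is a disc. For a side $e$, let $\Delta_e$ be the open triangle with base $e$ and apex $0$. In $X$, the set $\Delta_e\cup e\cup\Delta_{-e}$ is a parallelogram on which $\iota$ acts by a half-turn. Its quotient is a disc that meets $Z_0$ in a copy of $\Delta_e$.

These discs are disjoint for distinct pairs $\pm e$, and together with $Z_0$ they cover $Z$. By van Kampen's theorem, the union of $Z_0$ with finitely many of them is simply connected. Every loop lies in such a union.

**Step 2: $Z$ is conformally the unit disc.** Otherwise, by uniformization, the quotient map is a proper holomorphic map $z:X\to\mathbb C$ of degree two. For $R>1$ put
$$\chi_R=\min\Big(1,\frac{\log^+|z|}{\log R}\Big).$$
As a function on $Q$, it is Lipschitz and equals 1 near $K$. As $R\to\infty$ we have $\int_Q\chi_R\to0$ and $\|\nabla\chi_R\|_2^2=4\pi/\log R\to0$.

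Integrating along segments in the convex set $Q$ gives, for $a\in K$,
$$1-\int_Q\chi_R\le c_Q\int_Q\frac{|\nabla\chi_R(\xi)|}{|\xi-a|}\,d^2\xi. \tag{10}$$

Since $K$ has positive capacity, it carries a probability measure $\sigma$ of finite logarithmic energy. The function $\xi\mapsto\int|\xi-a|^{-1}d\sigma(a)$ lies in $L^2(Q)$, because
$$\int_Q\frac{d^2\xi}{|\xi-a|\,|\xi-a'|}\le c_Q'\Big(1+\log^+\frac1{|a-a'|}\Big).$$
Integrate (10) against $\sigma$, apply Cauchy–Schwarz, and let $R\to\infty$. This gives $1\le0$, a contradiction.

**Step 3: invariant functions.** Let $z:X\to\mathbb D$ be the quotient map. The $\iota$-invariant function $z'/\overline{z'}$ defines $\nu$ almost everywhere on $\mathbb D$. Put $\nu=0$ outside $\mathbb D$. Take $\phi_\zeta$ from (Q3) and set $F_\zeta=\phi_\zeta\circ z$. Then $|F_\zeta|\le2$, the value $F_\zeta(x)$ is holomorphic in $\zeta$, and in the flat charts
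$$\bar\partial F_\zeta=\zeta\,\partial F_\zeta .$$

By the theorems of Fatou and Fubini, for almost every $\theta$ the limit
$$F^\theta(x)=\lim_{r\uparrow1}F_{-re^{2i\theta}}(x)$$
exists for almost every $x$. By bounded convergence, $(e^{i\theta}\partial+e^{-i\theta}\bar\partial)F^\theta=0$ in the sense of distributions.

This operator is the derivative in direction $\theta$. So in each flow box, $F^\theta$ agrees almost everywhere with a function of the transverse coordinate. Every compact orbit segment is covered by finitely many flow boxes. Hence $F^\theta\circ\varphi_t^\theta=F^\theta$ almost everywhere, for every $t$.

Finally, suppose $z(x)\ne z(y)$. The bounded holomorphic function $\zeta\mapsto F_\zeta(x)-F_\zeta(y)$ is not identically zero, so its boundary values are nonzero almost everywhere. By Fubini's theorem, for almost every $\theta$ we have $F^\theta(x)\ne F^\theta(y)$ for almost every pair $(x,y)$. Thus every level set of $F^\theta$ has area zero. ∎

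## 7. Proof of Theorem C

Given an arrangement, cut the top edge of the unit square accordingly and cut the bottom edge symmetrically about the centre. Leave the vertical edges undivided. This defines a surface $X(Q,K)$.

For $0<\theta<\pi$, its flow is the suspension of $S\circ R_{\cot\theta}$ with constant return time. The extra pair of vertical sides shifts the index of $r_n$ by one, which does not affect $(*)$. So Theorem A gives the first assertion.

Now suppose that $(*)$ fails. Since $r_n$ decreases,
$$\sum_k2^{-k}\log(1/r_{2^k})<\infty. \tag{11}$$

Order the intervals by the van der Corput sequence $t_1,t_2,\ldots=\frac12,\frac14,\frac34,\frac18,\ldots$, which is the orbit of $0$ under $\mathfrak a$. More precisely, put
$$g(t)=\sum_{n:\ t_n\le t}\lambda_n,$$
and take the intervals $(g(t_n)-\lambda_n,\,g(t_n))$. They form an arrangement, and the image of $g$ lies in their complement $K'\subset[0,1]$.

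Any $2^k$ consecutive terms of $(t_n)$ visit each half-open dyadic interval of length $2^{-k}$ exactly once. If $|t-t'|>2^{1-k}$, such a dyadic interval lies strictly between $t$ and $t'$. Therefore
$$|g(t)-g(t')|\ge\sum_{i\ge1}\lambda_{i2^k}\ge2^{-k}r_{2^k}.$$
Split the pairs $(t,t')$ according to $2^{1-k}<|t-t'|\le2^{2-k}$. By (11),
$$\int_0^1\!\!\int_0^1\log\frac1{|g(t)-g(t')|}\,dt\,dt'\le\sum_{k\ge2}2^{3-k}\log\frac{2^k}{r_{2^k}}<\infty .$$

So the image of Lebesgue measure under $g$ has finite logarithmic energy, and $K'$ has positive capacity. Theorem B gives the second assertion. ∎
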